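\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Malle's Conjecture for $S_3\times S_3$ Sextic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The group $S_3\times S_3$ acts transitively on six points, and Malle's conjecture predicts that the number of sextic fields with this Galois group and discriminant at most $X$ grows like $X^{1/2}\log X$. We prove this over $\Q$, with an explicit constant and an error term $O(X^{1/2}(\log\log X)^{12})$.
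\end{abstract}

\maketitle

\section{Introduction}

Let $G=S_3\times S_3$ act on the six elements of $S_3$ by $(g_1,g_2)\cdot x=g_1xg_2^{-1}$. This is the transitive group 6T9. We call $L$ an \textit{$S_3\times S_3$ sextic field} if the Galois group of its normal closure acts in this way on the embeddings of $L$. If $N(X)$ is the number of isomorphism classes of such fields with $|D_L|\le X$, then Malle's conjecture \cite{Mal02,Mal04} predicts that
$$N(X)\sim cX^{1/2}\log X$$
for some $c>0$. Ten of the twelve solvable transitive groups of degree six have been counted asymptotically over $\Q$. They are 6T1 \cite{Wri}, 6T2 \cite{BF,BW}, 6T3 \cite{MTTW}, 6T6 and 6T11 \cite{Klu12}, the groups 6T4, 6T5, 6T8 and 6T13 \cite{ALWW}, and most recently 6T7 \cite{Yuan}. The other two are $G$ and $C_3^2\rtimes C_4$. For $G$, to our knowledge, even the bound $N(X)\ll X^{1/2+\epsilon}$ was open. Theorem 1.11 of \cite{ALWW} bounds $N(X)$ by a mean value of products of two $3$-class numbers, and the available estimates for that mean lose a power of $X$.

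We prove Malle's conjecture for $G$, which leaves $C_3^2\rtimes C_4$ as the only open solvable case in degree six.

\begin{theorem}\label{main}
As $X\to\infty$,
$$N(X)=(\alpha+\beta)X^{1/2}\log X+O\big(X^{1/2}(\log\log X)^{12}\big).$$
Here $\alpha=\sum_k\alpha(k)$ and $\beta=\sum_k\beta(k)$ are positive constants, obtained by summing the Euler products \eqref{alpha} and \eqref{beta} over all quadratic fields $k$. The term with $\beta$ is the contribution of the fields whose normal closure contains a pure cubic field.
\end{theorem}

The field $k$ is the unique quadratic subfield of $L$. A sum over subfields is the expected form of the constant when the elements of minimal index lie in a proper normal subgroup \cite{ALWW,LS}. The term $\beta$ comes from the cube roots of unity, as in Kl\"uners' counterexample \cite{Klu05}, although here they change only the constant and not the power of $\log X$.

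We can also restrict $k$ and prescribe finitely many completions of $L$. Let $\Sigma=(\Sigma_v)_v$, where $\Sigma_v$ is a set of isomorphism classes of sextic \'etale $\Q_v$-algebras, and suppose that $\Sigma_v$ is the set of all of them for almost every $v$. A continuous homomorphism $\phi=(\phi_1,\phi_2):G_{\Q_v}\to G$ defines such an algebra $L_\phi$. Write $\Disc(\phi)$ for the norm of its discriminant ideal, with $\Disc(\phi)=1$ if $v=\infty$. For characters $\theta_1,\theta_2:G_{\Q_v}\to\{\pm1\}$, put
$$\mu_v(\theta_1,\theta_2)=\frac19\sum_{\substack{\sgn\phi_1=\theta_1,\ \sgn\phi_2=\theta_2\\ L_\phi\in\Sigma_v}}\Disc(\phi)^{-1/2}.$$
Let $\chi_k$ be the character of $k$ and $\omega$ the character of $\Q(\sqrt{-3})$. We set
$$\alpha_v(k)=\frac12\sum_{\theta:G_{\Q_v}\to\{\pm1\}}\mu_v(\theta,\theta\chi_k),\qquad \beta_v(k)=\mu_v(\omega,\omega\chi_k),$$
and
\begin{align}
\alpha(k,\Sigma)&=\frac{L(1,\chi_k)}{16}\,\alpha_\infty(k)\prod_p\left(1-\frac1p\right)^2\left(1-\frac{\chi_k(p)}p\right)\alpha_p(k),\label{alpha}\\
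\beta(k,\Sigma)&=\frac{L(1,\chi_k)^2}{24}\,\beta_\infty(k)\prod_p\left(1-\frac1p\right)^2\left(1-\frac{\chi_k(p)}p\right)^2\beta_p(k),\label{beta}
\end{align}
except that $\beta(\Q(\sqrt{-3}),\Sigma)=0$. We omit $\Sigma$ when it imposes no condition. In that case the factors at $\infty$ and at $p\ge5$ are as follows.
$$\begin{array}{c|c|c}
 &\alpha_v(k)&\beta_v(k)\\ \hline
v=\infty,\ k\text{ real}&5/9&1\\
v=\infty,\ k\text{ imaginary}&1/3&1/3\\
p\nmid D_k&1+(2+\chi_k(p))p^{-1}+2p^{-2}&1+(2+2\chi_k(p))p^{-1}+(3+\chi_k(p))p^{-2}\\
p\mid D_k&2p^{-3/2}(1+p^{-1})&p^{-3/2}(1+2p^{-1})
\end{array}$$
In particular, both \eqref{alpha} and \eqref{beta} are $O(|D_k|^{-3/2+\epsilon})$.

\begin{theorem}\label{local}
Let $\Sigma$ be as above and let $\mathcal K$ be any set of quadratic fields. Let $N(\mathcal K,\Sigma;X)$ be the number of fields $L$ counted by $N(X)$ whose quadratic subfield lies in $\mathcal K$ and for which $L\otimes\Q_v\in\Sigma_v$ for every $v$. Then
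$$N(\mathcal K,\Sigma;X)=\sum_{k\in\mathcal K}\big(\alpha(k,\Sigma)+\beta(k,\Sigma)\big)X^{1/2}\log X+O_\Sigma\big(X^{1/2}(\log\log X)^{12}\big).$$
\end{theorem}

The proof requires a bound for the mean square of $h_3(K)=\#\Cl(K)[3]$ over quadratic fields, and it cannot afford to lose a factor of $\log X$ there. The bound of Heath-Brown and Pierce \cite{HP} for this sum is $X^{23/18+\epsilon}$, so we prove the estimate we need along the way.

\begin{theorem}\label{moment}
We have
$$\sum_{\substack{[K:\Q]=2\\ |D_K|\le X}}h_3(K)^2\ll X.$$
\end{theorem}

\subsection{Notation}
For a number field $K$, we write $\OO_K$, $D_K$, $\Cl(K)$ and $G_K$ for its ring of integers, discriminant, class group and absolute Galois group. An integral ideal is \textit{primitive} if no rational prime divides it. We identify quadratic characters of $G_\Q$ with primitive Dirichlet characters. The $j$-fold divisor function is $\tau_j$, with $\tau=\tau_2$, and $\varphi$ is Euler's function. The valuation $v_p$ on $\overline{\Q}_p$ satisfies $v_p(p)=1$. Implied constants may depend on $\epsilon$, and in Sections 2 and 5 also on $\Sigma$.

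\section{Setup}

Put $Y=X^{1/2}$, and let $m$ be the product of $2$, $3$ and the other primes at which $\Sigma$ imposes a condition. The normalizer of $G$ in $S_6$ is $S_3\wr C_2$ and its centralizer is trivial, so each isomorphism class of $S_3\times S_3$ sextic fields comes from exactly $72$ surjections $\phi:G_\Q\to G$. At a tame prime $p$, the exponent of $p$ in $D_L$ is six minus the number of cycles of a generator $(g_1,g_2)$ of inertia. It depends only on the orders of $g_1$ and $g_2$:
\begin{equation}\label{table}
\begin{array}{c|ccccc}
\text{orders}&2,2&3,3&2,1&3,1&2,3\\ \hline
v_p(D_L)&2&2&3&4&5
\end{array}
\end{equation}

We sort the surjections by the characters $\chi_i=\sgn\phi_i$. A \textit{pair} will mean an ordered pair $\chi=(\chi_1,\chi_2)$ of distinct nontrivial quadratic characters such that $\chi_1\chi_2=\chi_k$ for some $k\in\mathcal K$. Write the prime-to-$m$ parts of their conductors as $ad_1$ and $ad_2$ with $(d_1,d_2)=1$, and put
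$$H=H(\chi)=a(d_1d_2)^{3/2},\qquad \chi_i^*=\omega\chi_i.$$
Let $M_i$ be $\F_3$ with $G_\Q$ acting through $\chi_i$, and let $M=M_1\oplus M_2$. The action on the Cartier dual $M_i^*$ is through $\chi_i^*$.

The homomorphisms $\phi$ that lift $\chi$ correspond to cocycles with values in $M$. Each class $x=(x_1,x_2)\in H^1(\Q,M)$ contains nine cocycles, and they give conjugate homomorphisms, hence a single \'etale algebra $L_x$. Since $M_1\not\cong M_2$, the only submodule of $M$ that surjects onto both summands is $M$. Thus $\phi$ is surjective exactly when $x_1\ne0$ and $x_2\neq0$, and
\begin{equation}\label{classes}
8N(\mathcal K,\Sigma;X)=\sum_\chi\#\big\{x\in H^1(\Q,M):x_1,x_2\ne0,\ |D_{L_x}|\le X,\ L_x\otimes\Q_v\in\Sigma_v\text{ for all }v\big\}.
\end{equation}

We evaluate the generating series of the classes $x$ with the Poisson summation formula of Alberts and O'Dorney \cite{AO}. (For cubic fields with a given resolvent, the analogous series was found by Cohen and Thorne \cite{CT}.) Let $f_v$ be functions on the groups $H^1(\Q_v,M)$, equal for almost all $v$ to the indicator function of the unramified classes. The formula states that
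\begin{equation}\label{poisson}
\sum_{x\in H^1(\Q,M)}\prod_vf_v(x)=\frac{\#H^0(\Q,M)}{\#H^0(\Q,M^*)}\sum_{\psi\in H^1(\Q,M^*)}\prod_v\hat f_v(\psi),
\end{equation}
where
$$\hat f_v(\psi)=\frac1{\#H^0(\Q_v,M)}\sum_{x\in H^1(\Q_v,M)}f_v(x)\langle x,\psi\rangle_v$$
and $\langle\ ,\ \rangle_v$ is the local Tate pairing with values in $\C^\times$. We take $f_v(x)=\Disc(x)^{-s/2}$ if $L_x\in\Sigma_v$, and $f_v(x)=0$ otherwise. A local class contains $9/\#H^0(\Q_v,M)$ cocycles, so $\hat f_v(0)=\mu_v(\chi_1,\chi_2)$ at $s=1$.

For $p\nmid m$, the function $f_p$ is invariant under translation by unramified classes. Hence only those $\psi=(\psi_1,\psi_2)$ that are unramified outside $m$ contribute, and all sums over $\psi$ will be restricted to this finite group. Let $h(n)$ be the sum of $h_3(K)$ over the $O(1)$ fields $K$ of degree at most two for which the prime-to-$m$ part of $|D_K|$ is $n$. Restricting $\psi_i$ to the field of $\chi_i^*$ and using class field theory, we find that
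\begin{equation}\label{numberpsi}
\#\{\psi\}\ll h(ad_1)h(ad_2).
\end{equation}

Together, $\psi_i$ and $\chi_i^*$ define a homomorphism $G_\Q\to\F_3\rtimes\{\pm1\}=S_3$. Let $\pi_i$ be its composition with the irreducible two-dimensional representation of $S_3$, and let $\lambda_i(p)$ be the trace of Frobenius at a prime $p\nmid mad_i$. For such $p$, the quotient of $H^1(\Q_p,M_i)$ by its unramified subgroup is dual to the unramified subgroup of $H^1(\Q_p,M_i^*)$. It is trivial if $\chi_i^*(p)=-1$ and has order $3$ otherwise. The sum of $\langle\,\cdot\,,\psi_i\rangle_p$ over its nonzero elements is therefore $0$, $2$ or $-1$, and in each case this is $\lambda_i(p)$. If $p\mid ad_i$, then $H^1(\Q_p,M_i)=0$. With \eqref{table}, this gives
\begin{equation}\label{factors}
\hat f_p(\psi)=\begin{cases}
1+\lambda_1(p)\lambda_2(p)p^{-s}+(\lambda_1(p)+\lambda_2(p))p^{-2s}&\text{if }p\nmid mad_1d_2,\\
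p^{-s}&\text{if }p\mid a,\\
p^{-3s/2}(1+\lambda_{3-i}(p)p^{-s})&\text{if }p\mid d_i.
\end{cases}
\end{equation}
Also $\hat f_\infty(\psi)=1/\#H^0(\R,M)$ when there is no condition at $\infty$. These formulas give the table in the introduction.

Define
$$Z(s;\chi,\psi)=\frac1{\#H^0(\Q,M^*)}\prod_v\hat f_v(\psi).$$
We apply \eqref{poisson} with ramification allowed at only finitely many primes, and then let this set grow. For $\re s>1$, the result is that $\sum_\psi Z(s;\chi,\psi)$ equals the sum of $|D_{L_x}|^{-s/2}$ over the classes $x$ satisfying $\Sigma$. Let $S(\chi,\psi)$ be the sum, over $n\le X$, of the coefficients of $n^{-s/2}$ in $Z(s;\chi,\psi)$. Let $N_0(\chi)$ be the number of classes satisfying $\Sigma$ for which $|D_{L_x}|\le X$ and $x_1$ or $x_2$ vanishes. Both are zero if $H>Y$, so \eqref{classes} becomes
\begin{equation}\label{thesum}
8N(\mathcal K,\Sigma;X)=\sum_{H(\chi)\le Y^{1/20}}\sum_\psi S(\chi,\psi)+\sum_{Y^{1/20}<H(\chi)\le Y}\sum_\psi S(\chi,\psi)-\sum_{H(\chi)\le Y}N_0(\chi).
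\end{equation}

The sum $S(\chi,\psi)$ has length $Y/H$, so we are counting under a hyperbola, and every dyadic range of $H$ contributes equally to the main term. The terms with $\psi\ne0$ oscillate, but near $H=Y$ they are too short to cancel. There we must know that the quantity in \eqref{numberpsi} is small on average, which is the purpose of Theorem \ref{moment}.

Section 3 attaches a ternary cubic form and a plane to each subgroup $(\Z/3\Z)^2$ of a class group. Section 4 counts these objects and proves Theorem \ref{moment}. The three sums in \eqref{thesum} are estimated in Section 5.

\section{The Fourth Class}

Let $K\subset\C$ be an imaginary quadratic field of discriminant $D$, and let $V\subset\Cl(K)$ be isomorphic to $(\Z/3\Z)^2$. The group $V$ has four subgroups of order three. Three of them will give a ternary cubic form with small coefficients. The fourth corresponds, as in the classical theory of Eisenstein, to a binary cubic form. We will find a large multiple of that form by restricting the ternary form to a plane.

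For a class $A$, let $n(A)=n(A^{-1})$ be the least norm of an integral ideal in $A$. Choose generators $A_1,A_2$ of two subgroups of order three for which $n$ is smallest. Then $A_3=(A_1A_2)^{-1}$ and $A_4=A_2A_3^{-1}$ generate the other two. For $i=1,2$, let $\fa_i\in A_i$ be an integral ideal of norm $n(A_i)$, which is necessarily primitive, and let $\xi_i\in\C$ be a cube root of a generator of $\fa_i^3$.

\begin{lemma}\label{third}
There are a primitive ideal $\fa_3\in A_3$ and a cube root $\xi_3$ of a generator of $\fa_3^3$ such that $\gamma=\xi_1\xi_2\xi_3$ lies in $K$,
$$|\xi_3|\gg|D|^{1/4},\qquad |\xi_1\xi_3|,\,|\xi_2\xi_3|\ll|D|^{1/2},$$
and $\big|(\im\gamma)^3-\im(\xi_1^3)\im(\xi_2^3)\im(\xi_3^3)\big|\gg|\gamma|^3$.
\end{lemma}

\begin{proof}
The lattice $\fa_1\fa_2/(\xi_1\xi_2)\subset\C$ has covolume $|D|^{1/2}/2$, and its shortest vector has length $n(A_3)^{1/2}\ge|\xi_1|,|\xi_2|$. Any primitive vector $\xi_3$ in it gives a primitive ideal $\fa_3=\xi_1\xi_2\xi_3(\fa_1\fa_2)^{-1}$ in $A_3$, and $\xi_3^3$ generates $\fa_3^3$. Let $v_1,v_2$ be a reduced basis and put $r=\lceil|v_2|/|v_1|\rceil$. The vectors $v_2+jrv_1$ with $0\le j\le3$ are primitive and have length $\asymp|v_2|$, so they satisfy the displayed bounds. The angles between the four lines that they span are bounded below.

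The function $\xi\mapsto\im(\xi_1\xi_2\xi)^3-\im(\xi_1^3)\im(\xi_2^3)\im(\xi^3)$ is a cubic form in $\xi$ and $\bar\xi$. Its coefficient of $\xi^2\bar\xi$ has absolute value $\frac38|\xi_1\xi_2|^3$. By Lagrange interpolation, it has size $\gg|\xi_1\xi_2\xi|^3$ at one of the four vectors.
\end{proof}

We fix one such choice for each $(D,V)$. Put $[x]_0=(x-\bar x)/\sqrt D$, which is an integer for $x\in\OO_K$, and let $g$ be the greatest common divisor of $[\gamma]_0$ and the three numbers $[\xi_i^3]_0$. We define
$$[x]=[x]_0/g,\qquad z_i=[\xi_i^3],\qquad c=[\gamma],\qquad \Delta=c^3-z_1z_2z_3,$$
and
$$F(X_1,X_2,X_3)=z_1X_1^3+z_2X_2^3+z_3X_3^3-3cX_1X_2X_3.$$
Lemma \ref{third} shows that $\Delta\ne0$. Also $z_i\neq0$, since otherwise $\fa_i=\bar\fa_i$ and $A_i^2=1$.

\begin{lemma}\label{valuations}
Let $p$ be a prime.
\begin{enumerate}
\item If $p$ divides both $g$ and $|\gamma|^2$, then $p^2\nmid g$, $p\OO_K=\fp^2$, and $\fp$ divides at least two of the $\fa_i$.
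\item If $p\mid\Delta$, then either $p$ divides at most one of the $z_i$, or $p\mid c$ and the valuations $v_p(z_i)$ are $1,1,0$ in some order.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\OO_p=\OO_K\otimes\Z_p$. First suppose that $p\nmid|\gamma|^2$, so that $\gamma$ and the $\xi_i^3$ are units of $\OO_p$. If $p$ divides $\Delta$ and two of the $z_i$, then it divides $c$. Hence $\gamma$ and two of the $\xi_i^3$ are units of the order $\Z_p+pg\OO_p$. Since $\gamma^3=\xi_1^3\xi_2^3\xi_3^3$, so is the third, and this contradicts the definition of $g$.

Now suppose that $p$ divides $|\gamma|^2$. As the $\fa_i$ are primitive, $p$ is not inert. If $p$ splits, then $p\nmid[x]_0$ for every $x$ divisible by exactly one prime above $p$. So $p\nmid[\xi_i^3]_0$ whenever $p$ divides the norm of $\fa_i$, and in particular $p\nmid g$. If $p$ divides two of the $z_i$, then exactly one $\fa_i$ has norm divisible by $p$. This gives $p\nmid c$ and $p\nmid\Delta$.

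Finally, let $p\OO_K=\fp^2$. Every uniformizer generates $\OO_p$ over $\Z_p$, so an element $x$ of $\fp$-adic valuation $2j+1$ has $v_p([x]_0)=j$. Thus $v_p([\xi_i^3]_0)=1$ when $\fp\mid\fa_i$. If this happens for exactly one $i$, then $p\nmid[\gamma]_0$, and $p$ divides neither $g$ nor $\Delta$. If it happens for at least two $i$, then $p\mid[\gamma]_0$ and $p^2\nmid g$. In that case two of the $z_i$ are units if $p\mid g$, and the valuations are $1,1,0$ if $p\nmid g$.
\end{proof}

We now bring in the fourth class. Put
$$\eta=(\eta_1,\eta_2,\eta_3)=(\xi_2\bar\xi_3,\ \xi_3\bar\xi_1,\ \xi_1\bar\xi_2),$$
and define an $\R$-linear map $\ell:\C\to\R^3$ by $\ell(\nu)=([\nu\bar\eta_1],[\nu\bar\eta_2],[\nu\bar\eta_3])$.

\begin{lemma}\label{fourth}
There is a lattice $I\subset\C$ of covolume $g|D|^{1/2}/2$ with the following properties. Every nonzero $\nu\in I$ satisfies $|\nu|\ge|\xi_1|$. The function $f(\nu)=[\nu^3]$ is an integral binary cubic form on $I$, of discriminant $-27g^2D$. The map $\ell$ embeds $I$ in $\Z^3$, and
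\begin{equation}\label{identity}
F(\ell(\nu))=\Delta f(\nu).
\end{equation}
\end{lemma}

\begin{proof}
The numbers
\begin{equation}\label{inK}
\eta_1^3=\xi_2^3\bar\xi_3^3,\qquad \eta_2\bar\eta_1=\xi_3^3\bar\gamma/|\xi_3|^2,\qquad \eta_1\bar\eta_3=\xi_2^3\bar\gamma/|\xi_2|^2
\end{equation}
lie in $K$. The algebraic integers in $K\eta_1$ form the lattice $I_0=\eta_1(\fa_2\bar\fa_3)^{-1}$, of covolume $|D|^{1/2}/2$. For $\nu,\nu',\nu''\in I_0$, the products $\nu\bar\eta_i$ and $\nu\nu'\nu''$ lie in $\OO_K$. If $\nu\neq0$, then $|\nu|^2$ is the norm of an integral ideal in $A_4$, so $|\nu|^2\ge n(A_4)\ge|\xi_1|^2$.

We define a sublattice $I\subset I_0$ of index $g$ by a condition at each $p\mid g$. If $p\nmid|\gamma|^2$, multiplication by $\bar\eta_1$ identifies $I_0\otimes\Z_p$ with $\OO_p$, and we take the preimage of $\Z_p+g\OO_p$. This order contains the numbers in \eqref{inK} and their conjugates, so it contains the products $\nu\bar\eta_i$ and $\nu\nu'\nu''$ for vectors in $I$. If $p$ divides $|\gamma|^2$, we take $\fp I_0$. By Lemma \ref{valuations}, every $\eta_i$ is divisible by $\fp$, so the same products lie in $p\OO_p$. Hence $[\nu\bar\eta_i]$ and $[\nu\nu'\nu'']$ are integers on $I$.

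Put $\delta=g\sqrt D$. In the coordinates $\nu,\bar\nu$, the form $f=(\nu^3-\bar\nu^3)/\delta$ has discriminant $-27\delta^{-4}$. Passing to a basis of $I$ multiplies this by $\delta^6$.

Since $\ell(\nu)=(\nu\bar\eta-\bar\nu\eta)/\delta$, equation \eqref{identity} follows from
\begin{equation}\label{diagonal}
F(s\eta+t\bar\eta)=\delta^2\Delta\,(s^3+t^3).
\end{equation}
Regard $\xi_i$ and $\bar\xi_i$ as independent variables, with $\delta$ fixed. Both sides are homogeneous of degree three in each pair $(\xi_i,\bar\xi_i)$, so we may put $\bar\xi_i=1$ and $\xi_i=u_i$. With indices modulo $3$ and $U=u_1u_2u_3$, we then have
$$\eta_i=u_{i+1},\qquad\bar\eta_i=u_{i+2},\qquad\delta z_i=u_i^3-1,\qquad\delta c=U-1.$$
In $\delta F(s\eta+t\bar\eta)$, the coefficient of $s^3$ is
$$\sum_i(u_i^3-1)u_{i+1}^3-3(U-1)U=(U-1)^3-\prod_i(u_i^3-1)=\delta^3\Delta.$$
With $W=\sum_iu_i^2u_{i+1}$, the coefficient of $3s^2t$ is
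$$\sum_i(u_i^3-1)u_{i+1}^2u_{i+2}-(U-1)\sum_iu_{i+2}^2u_i=UW-W-(U-1)W=0.$$
The other two coefficients follow on reversing the cyclic order. This proves \eqref{identity}. As $\Delta f$ has nonzero discriminant, it also shows that $\ell$ is injective.
\end{proof}

We write $J=\ell(I)\subset\Z^3$ and $z=(z_1,z_2,z_3)$.

\begin{lemma}\label{recover}
At most two pairs $(D,V)$ have the same $(z,c)$ and the same plane $J\otimes\Q$.
\end{lemma}

\begin{proof}
The restriction of $F$ to the plane has discriminant $-27D$ up to a square, which determines $D$. The complexified plane has basis $\eta,\bar\eta$, and by \eqref{diagonal} these vectors span the two zero lines of the Hessian of the restricted form. So there are at most two possibilities for $(\eta_1:\eta_2:\eta_3)$. These ratios determine the numbers $|\xi_i/\xi_j|$. They also determine the argument of $r_i=\xi_i^3/\gamma$, which equals that of $\eta_{i+2}/\eta_{i+1}$. Hence they determine $r_i$.

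Since $\eta$ and $\bar\eta$ are independent, some $r_i$ is not real. The equations $[\gamma]=c$ and $[r_i\gamma]=z_i$ then determine $\gamma/g$, and so each $\xi_i^3/g$. This determines the ideal $\fa_i/\bar\fa_i$, whose class is $A_i^2$.
\end{proof}

\subsection{Local Types and the Fourth Class}
The identity \eqref{identity} says that $F$ vanishes modulo $\Delta$ on $J$. Since $F$ degenerates modulo $\Delta$, this is a strong restriction on $J$. To state it, we attach two numbers to each $(z,c)\in\Z^4$ with $z_1z_2z_3\Delta\ne0$. The first is the largest integer $e$ such that $e\mid c$ and $e^3\mid\Delta$. For the second, fix a large absolute constant $B$, and for $p\nmid z_2z_3$ let $\rho(p)$ be the number of solutions of $z_2r^3\equiv z_3\pmod p$. Let $w$ be the multiplicative function with
$$w(p^n)=\begin{cases}\rho(p)+Bp^{-1/2}&\text{if }n=1\text{ and }p\nmid6cz_2z_3,\\ Bn^3&\text{otherwise,}\end{cases}$$
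and put $w(z,c)=w(|\Delta|)$.

\begin{lemma}\label{types}
Fix $(z,c)$ and $Q\ge1$. The pairs $(D,V)$ with this value of $(z,c)$ and with $g<2Q$ can be divided into $O(Q^{1/2}w(z,c))$ sets with the following property. If $v,v',v''$ lie in lattices $J,J',J''$ belonging to the same set, then $\Delta$ divides $9e\det(v,v',v'')$.
\end{lemma}

\begin{proof}
For each $p^n\,\|\,\Delta$ we assign a type to $J$. We then group together the lattices that have the same type at every $p$. Lemma \ref{valuations} leaves two cases.

Suppose that $p\mid c$ and that the valuations of $z_1,z_2,z_3$ are, say, $1,1,0$. Then $n=2$. For $v\in J$, the congruence $F(v)\equiv0\pmod{p^2}$ gives first $p\mid v_3$ and then $(z_1/p)v_1^3+(z_2/p)v_2^3\equiv0\pmod p$. The image of $J$ in $\F_p^3$ is therefore zero or one of at most three lines. We take this image as the type. Three vectors on one line modulo $p$ have determinant divisible by $p^2$.

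Otherwise two of the $z_i$ are units, say $z_2$ and $z_3$; when $p\nmid c$ we always choose these two. Let $t_2,t_3$ be their cube roots and $\zeta$ a primitive cube root of unity, in an extension of $\Q_p$ of degree at most $18$. Put
$$L_j=\frac c{t_2t_3}X_1+\zeta^jt_2X_2+\zeta^{2j}t_3X_3\qquad(j=0,1,2).$$
Then $L_0L_1L_2=F+\Delta X_1^3/(z_2z_3)$, so on $J$ we have
\begin{equation}\label{triangle}
L_0L_1L_2=\Delta\left(f+\frac{X_1^3}{z_2z_3}\right).
\end{equation}
Let $a_j$ be the smaller of $n$ and $\min_{v\in J}v_p(L_j(v))$. By Gauss's lemma, $a_0+a_1+a_2\ge n$. We take $(a_0,a_1,a_2)$ as the type, so there are $O(n^3)$ types.

Let $v,v',v''$ come from lattices of one type. The forms $L_0,L_1,L_2$ have determinant $\pm3\sqrt{-3}\,c$, and so
$$v_p\big(9\det(v,v',v'')\big)\ge n-v_p(c).$$
Any two of the $L_j$, together with $X_1$, have determinant $\sqrt{-3}$ times a unit. Using the two with the largest $a_j$, we see that the same valuation is at least $2n/3$. As it is an integer, it is at least $n-\lfloor n/3\rfloor$. The two bounds show that it is at least $n-v_p(e)$.

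We can count the types more precisely when $n=1$ and $p\nmid6cg$. The extension $\Q_p(t_2,t_3,\zeta)$ is then unramified, so each $a_j$ is $0$ or $1$. If two of them were $1$, then \eqref{triangle} would give $f\equiv-X_1^3/(z_2z_3)\pmod p$. This would force $p^2$ to divide the discriminant $-27g^2D$ of $f$, which is impossible. Hence exactly one $a_j$ is $1$. Now $L_j$ is a unit multiple of
$$\frac c{z_2r_j}X_1+X_2+r_jX_3,\qquad r_j=\zeta^jt_3/t_2,$$
and $G_{\Q_p}$ permutes these forms as it permutes the $r_j$. It follows that the index with $a_j=1$ has $r_j\in\Q_p$, which leaves $\rho(p)$ types.

Let $u<2Q$ be the product of the primes $p\mid g$ with $p\,\|\,\Delta$ and $p\nmid6c$. At these primes we use the bound $B$ for the number of types. Multiplying by $(2Q/u)^{1/2}>1$ and summing over $u$, we get at most $(2Q)^{1/2}w(z,c)$ sets.
\end{proof}

\section{Counting Pairs of Ideal Classes}

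We now count the pairs $(D,V)$ with $X/2<|D|\le X$. Put $P=X^{1/4}$, and divide the pairs into cells
$$R_i\le|\xi_i|<2R_i,\qquad Q\le g<2Q,$$
where $R_1,R_2,R_3,Q$ are powers of two. Write $R=R_1R_2R_3$ and $T=QP^2$. In a nonempty cell, Lemma \ref{third} gives
\begin{equation}\label{cell}
R_3\gg P,\qquad R_1R_3,\ R_2R_3\ll P^2,
\end{equation}
and
\begin{equation}\label{sizes}
z_i\ll R_i^3/T,\qquad c\ll R/T,\qquad|\Delta|\gg(R/T)^3.
\end{equation}
In particular $R\ll P^3$, so $T^3/R^2\gg1$.

\begin{lemma}\label{planes}
The number of pairs $(D,V)$ in a cell with a given value of $(z,c)$ is
$$O\big(Q^{1/2}e^2w(z,c)\,T^3/R^2\big).$$
\end{lemma}

\begin{proof}
We use the following observation. Suppose that a subset of $\Z^r$ spans $\R^r$, and that any $r$ of its elements have determinant at most $A$ in absolute value. Then it has at most $3^rA$ elements. Indeed, by Cramer's rule, every element has coordinates in $[-1,1]$ with respect to $r$ elements of maximal determinant.

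By Lemmas \ref{recover} and \ref{types}, it is enough to show that each set from Lemma \ref{types} gives $O(e^2T^3/R^2)$ planes within the cell. We keep one lattice $J$ for each plane, and we may assume that there are at least two. They generate a lattice $\mathcal M$ of rank three, whose index in $\Z^3$ is at least $|\Delta|/9e$. From now on we compute determinants and cross products in a basis of $\mathcal M$. For any $\nu\in\C$, we have $[\nu\bar\eta_i]\ll|\nu|R/(R_iT)$. If $\ell,\ell',\ell''$ are the maps belonging to three of our lattices, then \eqref{sizes} gives
\begin{equation}\label{det}
\det\big(\ell(\nu),\ell'(\nu'),\ell''(\nu'')\big)\ll\frac e{|\Delta|}\cdot\frac{R^2}{T^3}|\nu\nu'\nu''|\ll\frac eR|\nu\nu'\nu''|\qquad(\nu,\nu',\nu''\in\C).
\end{equation}

For each $J$, take a reduced basis $\nu_1,\nu_2$ of $I$, so that $|\nu_1\nu_2|\ll T$, and put $v_i=\ell(\nu_i)$. The integer vector $v_1\times v_2$ determines the plane. The identity
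$$\det(v_1\times v_2,\,v_1'\times v_2',\,v_1''\times v_2'')=\det(v_1,v_2,v_2')\det(v_1',v_1'',v_2'')-\det(v_1,v_2,v_1')\det(v_2',v_1'',v_2'')$$
and \eqref{det} show that any three of these vectors have determinant $O(e^2T^3/R^2)$. If they span $\R^3$, the observation completes the proof.

If they do not, all of the planes contain one primitive vector $v_0\in\mathcal M$. For each $J$, choose a new basis $\nu_1,\nu_2$ of $I$ with $\ell(\nu_1)\in\Z v_0$. Let $\nu_2^*$ be the component of $\nu_2$ orthogonal to $\nu_1$, so that $|\nu_1\nu_2^*|\ll T$. Lemma \ref{fourth} and \eqref{cell} give $|\nu_1|\ge R_1\gg R/T$, and hence $|\nu_2^*|\ll T^2/R$. For any two of the lattices, \eqref{det} now gives
$$\big|\det\big(v_0,\ell(\nu_2),\ell'(\nu_2')\big)\big|\le\big|\det\big(\ell(\nu_1),\ell(\nu_2^*),\ell'((\nu_2')^*)\big)\big|\ll eT^3/R^2.$$
The images of the vectors $\ell(\nu_2)$ in $\mathcal M/\Z v_0\cong\Z^2$ are pairwise independent, so we can apply the observation with $r=2$.
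\end{proof}

It remains to average $w(z,c)$. We use Shiu's theorem \cite{Shiu}. Let $f\ge0$ be multiplicative, with $f(p^n)\le A^n$ and $f(n)\ll_\epsilon n^\epsilon$, and let $0<\vartheta<1/2$. If $(b,q)=1$, $q<y^{1-\vartheta}$ and $x^\vartheta<y\le x$, then
$$\sum_{\substack{x-y<n\le x\\ n\equiv b\ (\mathrm{mod}\ q)}}f(n)\ll\frac y{\varphi(q)\log x}\exp\Big(\sum_{p\le x}\frac{f(p)}p\Big).$$
The implied constant depends only on $\vartheta$ and on the constants in the two bounds for $f$.

\begin{lemma}\label{averagew}
Let $Z_1,Z_2,Z_3\ge1$, and put $Z=(Z_1Z_2Z_3)^{1/3}$ and $\Lambda=\max Z_i/\min Z_i$. Then
$$\sum_{\substack{0<|z_i|\le Z_i,\ |c|\le Z\\ \Delta\ne0}}w(z,c)\ll Z^4\Lambda^\epsilon.$$
\end{lemma}

\begin{proof}
We always have $w(z,c)\ll Z^\epsilon$. This deals with the terms with $c=0$. It also proves the lemma when $\Lambda>\min Z_i$, since then $Z\le\Lambda^2$. So we may assume that $c\ne0$, that $Z$ is large, and that each $Z_i$ is at least $Z^{1/2}$.

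Fix $z_2,z_3,c$, and put $q=|z_2z_3|$ and $b=(c^3,q)$. The primes dividing $b$ divide $c$, so $w(|\Delta|)\le\tau(b)^{O(1)}w(|\Delta|/b)$. As $z_1$ varies, $\Delta/b$ runs through a reduced residue class modulo $q/b$, in an interval of length $2Z_1q/b$. We separate the positive and negative values and apply Shiu's theorem with $y=3Z_1q/b$ and $y\le x\ll Z^3$. For any fixed $A\geq1$, this gives
$$\sum_{z_1}w(z,c)\ll_A\left(\frac{\tau(b)|c|q}{\varphi(|c|)\varphi(q)}\right)^{B_1}\frac{Z_1}{\log Z}\prod_{\substack{p\le Z^{1/A}\\ p\nmid q}}\left(1+\frac{\rho(p)}p\right),$$
where $B_1$ is an absolute constant.

As a function of $c>0$, the quantity $(\tau(b)c/\varphi(c))^{B_1}$ is multiplicative and is nondecreasing on the powers of each prime. It is therefore a convolution $1*u$ with $u\ge0$, and its sum over $c\le Z$ is at most $Z\sum_nu(n)/n\ll Z(q/\varphi(q))^{O(1)}$. Extend $\rho$ by setting $\rho(p)=B_2$ for $p\mid q$, where $B_2$ is a sufficiently large absolute constant, and extend it multiplicatively to squarefree integers. Since $q$ has $O_A(1)$ prime factors above $Z^{1/A}$, we obtain
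$$\sum_{z_1,c}w(z,c)\ll_A\frac{Z_1Z}{\log Z}\prod_{p\le Z^{1/A}}\left(1+\frac{\rho(p)}p\right).$$

Expand the product as $\sum_n\rho(n)/n$. With these weights, the mean of $\log n$ is at most $B_2\sum_{p\le Z^{1/A}}(\log p)/p$. If $A$ is large enough, the terms with $n\le Z^{1/2}$ therefore make up at least half of the product. For such $n$, the function $\rho(n)$ is periodic modulo $n$ in $z_2$ and $z_3$, with mean $\prod_{p\mid n}(1+O(1/p))$. As $n\le Z_2,Z_3$, the sum of the product over $z_2$ and $z_3$ is $O(Z_2Z_3\log Z)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
Fix a cell. By \eqref{sizes}, the tuple $(z,c)$ lies in a box as in Lemma \ref{averagew}, with $Z_i\asymp R_i^3/T$ and $Z\asymp R/T$. By Lemma \ref{valuations}, each prime factor of $e$ divides just one $z_i$. We can therefore write $e=e_1e_2e_3$, $z_i=e_i^3z_i'$ and $c=ec'$. The local factors of $w(z,c)$ and $w(z',c')$ agree at $p\nmid e$, and comparing them at $p\mid e$ gives $w(z,c)\ll e^{1/2+\epsilon}w(z',c')$. Lemma \ref{averagew} now shows that
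$$\sum_{z,c}e^2w(z,c)\ll\sum_{e_1,e_2,e_3}e^{5/2+\epsilon}(Z/e)^4(\Lambda e^3)^{1/12}\ll(R/T)^4\Lambda^{1/12},$$
where the first sum is over the tuples that occur in the cell.

Let $R_0=\min(R_1,R_2)$. From \eqref{cell} we get $R\ll R_0P^2$ and $R_3/R_0\ll(P/R_0)^2$, so $\Lambda\ll(P^3/R)^6$. By Lemma \ref{planes}, the number of pairs in the cell is
$$\ll Q^{1/2}\frac{R^2}T\Lambda^{1/12}\ll XQ^{-1/2}\frac R{P^3}.$$
Summing over $Q$ and over $R_1,R_2\ll P^2/R_3$ gives $O(XP/R_3)$, and summing over $R_3\gg P$ gives $O(X)$.

The class group of $K$ has $(h_3(K)-1)(h_3(K)-3)/48$ subgroups $V$, so a dyadic sum proves the theorem for imaginary fields. For real fields it follows from Scholz's reflection theorem \cite{Sch}, which gives $h_3(\Q(\sqrt D))\le h_3(\Q(\sqrt{-3D}))$ for $D>0$.
\end{proof}

\section{Proving Theorems \ref{main} and \ref{local}}

We return to the notation of Section 2, and from now on $T=Y/H$. We assume that $X$ is large, and put
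$$\LL=\log\log X,\qquad\kappa=1/\LL.$$
Treating the primes below and above $\log X$ separately, we see that for fixed $A$ and all $n\le X$,
\begin{equation}\label{primes}
\prod_{p\mid n}\big(1+p^{-1+A\kappa}\big)\ll_A\LL.
\end{equation}
Three lemmas will prepare us for the sums in \eqref{thesum}. The first puts Theorem \ref{moment} in the form that we need.

\begin{lemma}\label{correlation}
For $1\le A\le Y$,
$$\sum_{H(\chi)\le A}h(ad_1)h(ad_2)(d_1d_2)^\kappa\ll A\LL^2.$$
Consequently,
\begin{equation}\label{weighted}
\sum_{H(\chi)\le Y}h(ad_1)h(ad_2)(d_1d_2)^\kappa\,T^{1-\kappa/2}\ll Y\LL^3.
\end{equation}
\end{lemma}

\begin{proof}
Each triple $(a,d_1,d_2)$ belongs to $O(1)$ pairs. With $r=(d_2/d_1)^{1/2-4\kappa}$, we have
$$2h(ad_1)h(ad_2)\le rh(ad_1)^2+r^{-1}h(ad_2)^2.$$
By symmetry we only need to treat the first term. Setting $n=ad_1$, we find that its contribution is
\begin{align*}
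&\ll\sum_{n\le A}h(n)^2\sum_{d_1\mid n}d_1^{-1/2+5\kappa}\sum_{d_2\le(A/n)^{2/3}d_1^{-1/3}}d_2^{1/2-3\kappa}\\
&\ll\sum_{n\le A}h(n)^2\left(\frac An\right)^{1-2\kappa}\sum_{d_1\mid n}d_1^{-1+6\kappa}.
\end{align*}
The inner sum is $O(\LL)$ by \eqref{primes}. What remains is $O(A/\kappa)$, by Theorem \ref{moment} and partial summation. To get \eqref{weighted}, sum over dyadic ranges of $H$.
\end{proof}

\begin{lemma}\label{factorization}
We can write $Z(s;\chi,\psi)=H^{-s}P(s)\sum_nb_nn^{-s}$, where $|b_n|\le\tau_4(n)$ and $P(s)$ is a linear combination of terms $j^{-s/2}$, $1\le j\ll1$, with bounded coefficients. Moreover,
$$\sum_nb_nn^{-s}=L(s,\pi_1\otimes\pi_2)E(s),$$
where $E(s)$ is holomorphic for $\re s>1/2$ and satisfies $E(s)\ll\prod_{p\mid ad_1d_2}(1+p^{-\re s})^4$ for $\re s\ge3/4$. The function $L(s,\pi_1\otimes\pi_2)$ is a product of Hecke $L$-functions and has conductor $O(H^2)$. It is entire if $\psi\neq0$, and for $\psi=0$ it equals
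\begin{equation}\label{principal}
\zeta(s)L(s,\chi_k)L(s,\chi_1^*)L(s,\chi_2^*).
\end{equation}
\end{lemma}

\begin{proof}
We let $P(s)$ be the product of the factors at $v\mid m\infty$, divided by $\#H^0(\Q,M^*)$. The factorization then follows from \eqref{factors}. At $p\mid ad_1d_2$, inertia acts on $\pi_1\otimes\pi_2$ through an involution with a two-dimensional fixed space. This gives the bounds for $E(s)$ and for the conductor.

If $\psi_i=0$, then $\pi_i=1\oplus\chi_i^*$, which gives \eqref{principal}. If $\psi_i\ne0$, then $\pi_i$ is irreducible and dihedral, unless $\chi_i=\omega$, in which case it is a sum of two characters of order three. If both $\pi_i$ are irreducible, then their joint image is $S_3\times S_3$, because $\chi_1^*\ne\chi_2^*$. In that case $\pi_1\otimes\pi_2$ is irreducible, and it is induced from a character of a biquadratic field. So for $\psi\ne0$, every irreducible constituent of $\pi_1\otimes\pi_2$ is monomial and nontrivial.
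\end{proof}

The main term for a pair $\chi$ is therefore
$$R(\chi)=\operatorname*{Res}_{s=1}\,Z(s;\chi,0)\frac{Y^s}s.$$
To sum these, we average special values of $L$-functions by a smooth approximation and the P\'olya--Vinogradov inequality. Friedrichsen \cite[Lemmas 5.2--5.4]{Fri} argues in the same way to sharpen an average from \cite{ASVW}.

\begin{lemma}\label{residues}
We have
$$\sum_{H(\chi)\le Y}R(\chi)=16\sum_{k\in\mathcal K}\big(\alpha(k,\Sigma)+\beta(k,\Sigma)\big)Y\log Y+O(Y).$$
The terms with $\beta$ come from the pairs in which one character is $\omega$.
\end{lemma}

\begin{proof}
Fix $k$, so that $d=d_1d_2$ is the prime-to-$m$ part of $|D_k|$. It suffices to prove the formula for this $k$ with error $O(Yd^{-3/2+\epsilon})$. If $d^{3/2}>Y$, then the sum is empty and the main term is within this error. So we assume that $d^{3/2}\le Y$.

The pairs containing $\omega$ are $(\omega,\omega\chi_k)$ and its reverse, and they occur when $k\ne\Q(\sqrt{-3})$. For them $\#H^0(\Q,M^*)=3$, and \eqref{principal} is $\zeta(s)^2L(s,\chi_k)^2$. Exchanging $\phi_1$ and $\phi_2$ does not change $L_\phi$. So each of the two pairs has
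$$R(\chi)=8\beta(k,\Sigma)Y\log Y+O(Yd^{-3/2+\epsilon}).$$

For the other pairs the pole is at most simple, and $R(\chi)=Yr(\chi)$ with
$$r(\chi)=L(1,\chi_k)\,\mu_\infty(\chi_1,\chi_2)\prod_p\left(1-\frac1p\right)\left(1-\frac{\chi_k(p)}p\right)\mu_p(\chi_1,\chi_2),$$
the primes being taken in increasing order. By Lemma \ref{factorization},
\begin{equation}\label{trivialr}
r(\chi)\ll H^{-1}(\log2H)^{O(1)}.
\end{equation}

Let $\mathcal S$ be the set of places dividing $md\infty$, and put $q=4md$. We can write $\chi_1=\theta\cdot(\frac\cdot a)$, where $\theta$ is one of the $2^{\#\mathcal S}$ characters of order at most two that are unramified outside $\mathcal S$. Every $\theta$ and every squarefree $a>1$ prime to $q$ occur. The restrictions of $\chi_1$ to the places in $\mathcal S$ depend only on $\theta$ and on $a$ modulo $q$. The resulting map
\begin{equation}\label{localization}
(\theta,\ a\bmod q)\longmapsto(\chi_{1,v})_{v\in\mathcal S}\in\prod_{v\in\mathcal S}\operatorname{Hom}(G_{\Q_v},\{\pm1\})
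\end{equation}
is a homomorphism to a group of order $4^{\#\mathcal S}$, and it is surjective by weak approximation.

For $p\notin\mathcal S$, put
$$u(p)=1+\frac{1+\chi_k(p)}p+\frac2{p^2},\qquad b(p)=\frac{(1+\chi_k(p))(1+1/p)}{u(p)},$$
and extend $u$ and $b$ multiplicatively. By \eqref{factors}, we have $\mu_p(\chi_1,\chi_2)=u(p)(1+b(p)\chi_1^*(p)/p)$ if $p\nmid a$, and $\mu_p(\chi_1,\chi_2)=1/p$ if $p\mid a$. Writing $\sum^\flat$ for a sum over squarefree integers prime to $q$, we get
\begin{equation}\label{ar}
a\,r(\chi)=C(\theta,a)\frac{\mathcal B(1,\chi_1^*)}{u(a)},\qquad\mathcal B(s,\chi_1^*)=\sideset{}{^\flat}\sum_n\frac{b(n)\chi_1^*(n)}{n^s},
\end{equation}
where
$$C(\theta,a)=L(1,\chi_k)\prod_{v\in\mathcal S}\mu_v(\chi_1,\chi_2)\prod_p\left(1-\frac1p\right)\left(1-\frac{\chi_k(p)}p\right)u(p)$$
and $u(p)$ is read as $1$ for $p\in\mathcal S$. This factor is $O(d^{-3/2+\epsilon})$, and it depends only on the image of $(\theta,a)$ under \eqref{localization}.

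For $\re s\ge1/2+\epsilon$, the series $\mathcal B(s,\chi_1^*)$ is $L(s,\chi_1^*)L(s,\chi_2^*)$ times a holomorphic function of size $O(d^\epsilon)$. Suppose that $1<a\le A$, and put $N=A^{4/3}$. Mellin inversion and the convexity bound give
$$\mathcal B(1,\chi_1^*)=\sideset{}{^\flat}\sum_n\frac{b(n)\,\theta\omega(n)}n\left(\frac na\right)e^{-n/N}+O\big(d^{1/4+\epsilon}A^{-1/6+\epsilon}\big).$$
We divide by $u(a)$ and sum over $a$ in a reduced class modulo $q$. The function equal to $1/u(a)$ on squarefree integers, and zero elsewhere, is a convolution $1*u'$ with $\sum_j|u'(j)|j^{-1/2-\epsilon}\ll1$. For $n>1$, the product of $(\frac n\cdot)$ with any character modulo $q$ is nonprincipal modulo $qn$. By P\'olya--Vinogradov and the trivial bound, its sum up to $x$ is $O(x^{1/2}(qn)^{1/4+\epsilon})$. Hence
$$\sideset{}{^\flat}\sum_{\substack{1<a\le A\\ a\equiv a_0\ (\mathrm{mod}\ q)}}\frac1{u(a)}\left(\frac na\right)=\mathbf 1_{n=1}\,\frac Aq\prod_{p\nmid q}\left(1-\frac1p\right)\left(1+\frac1{pu(p)}\right)+O\big(A^{1/2+\epsilon}(qn)^{1/4+\epsilon}\big).$$
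After summing over $n$, the total error for each $\theta$ and $a_0$ is $O(d^{1/4+\epsilon}A^{5/6+\epsilon})$.

We now sum \eqref{ar} over $\theta$ and $a_0$. The fibers of \eqref{localization} have $\varphi(q)2^{-\#\mathcal S}$ elements, which produces the factors $\alpha_v(k)$ for $v\in\mathcal S$. For $p\notin\mathcal S$, we have $u(p)+1/p=\alpha_p(k)$. Therefore
$$\sum_{\chi:\ 1<a\le A}a\,r(\chi)=16\alpha(k,\Sigma)A+O(dA^{6/7}).$$
We use this with partial summation for $a>d^{21}$, and we use \eqref{trivialr} for $a\le d^{21}$. It follows that the sum of $r(\chi)$ over $a\le Y/d^{3/2}$ is $16\alpha(k,\Sigma)\log Y+O(d^{-3/2+\epsilon})$, as required.
\end{proof}

The first sum in \eqref{thesum} is now straightforward. We apply Perron's formula to each term of $P(s)$, truncate at height $T^{1/6}$, and move the contour to $\re s=3/4$. On that line, convexity gives $L(s,\pi_1\otimes\pi_2)\ll(H^2|s|^4)^{1/8+\epsilon}$. Thus
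$$S(\chi,\psi)=\mathbf 1_{\psi=0}R(\chi)+O(HT^{6/7}).$$
By \eqref{numberpsi} and Lemma \ref{correlation}, there are $O(Y^{1/20}\LL^2)$ terms. Since $6/7+1/10<1$, we conclude that
\begin{equation}\label{first}
\sum_{H(\chi)\le Y^{1/20}}\sum_\psi S(\chi,\psi)=\sum_{H(\chi)\le Y^{1/20}}R(\chi)+O(Y).
\end{equation}

\subsection{The Second Sum}
In most of this range $T$ is too small for the convexity bound, and we use a zero-density estimate instead. Yuan \cite{Yuan} combines these two tools in a similar way for the group 6T7.

Let $\mathcal F$ be the set of the irreducible representations
$$\chi_i^*,\qquad \pi_i\text{ and }\pi_i\otimes\chi_{3-i}^*\quad(\psi_i\ne0),\qquad\pi_1\otimes\pi_2\quad(\psi_1,\psi_2\ne0)$$
that arise from pairs with $H\le Y$ and $\chi_1,\chi_2\ne\omega$. There are $O(X)$ of them, and their conductors are $O(X)$. Each is induced from a character of $\Q$, of a quadratic field, or of a biquadratic field. By automorphic induction \cite[Chapter 3]{AC}, they correspond to cuspidal automorphic representations of $\mathrm{GL}_1$, $\mathrm{GL}_2$ or $\mathrm{GL}_4$. These satisfy the Ramanujan conjecture and have $O(1)$ possible components at infinity.

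Kowalski and Michel \cite[Theorem 2]{KM} prove the following. Consider a set of $X^{O(1)}$ cuspidal automorphic representations of $\mathrm{GL}_n$ over $\Q$ that have conductor $X^{O(1)}$, satisfy the Ramanujan conjecture, and have the same component at infinity. For $\sigma\ge3/4$ and $U\ge2$, the total number of zeros of their $L$-functions with $\re s\ge\sigma$ and $|\im s|\le U$ is
$$\ll U^{O(1)}X^{O((1-\sigma)/(2\sigma-1))}.$$
We can therefore fix $0<\delta\le1/8$ so that, for all but $O(X^{1/1000})$ members $\pi$ of $\mathcal F$, the function $L(s,\pi)$ has no zero with $\re s\ge1-\delta$ and $|\im s|\le X^\delta$. We call these members \textit{good} and the others \textit{bad}. The next lemma is the usual approximation by a short Euler product (compare \cite[Section 2]{GS}).

\begin{lemma}\label{good}
If $\pi$ is good, then $L(s,\pi)\ll\LL^{\dim\pi}$ for $\re s\ge1-\kappa$ and $|\im s|\le X^\delta/2$.
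\end{lemma}

\begin{proof}
The Borel--Carath\'eodory theorem and the convexity bound show that $\log L(s,\pi)\ll\log X$ for $\re s\ge1-\delta/2$ and $|\im s|\le X^\delta-2$. Write $\log L(s,\pi)=\sum_na_nn^{-s}$ for $\re s>1$, and put $y=(\log X)^{4/\delta}$. Then
$$\sum_n\frac{a_n}{n^s}e^{-n/y}=\frac1{2\pi i}\int_{(1)}\log L(s+u,\pi)\,\Gamma(u)y^u\,du=\log L(s,\pi)+O(1),$$
as we see by moving the part of the contour with $|\im u|\le X^\delta/4$ to $\re u=-\delta/4$. The left side has absolute value at most
$$\dim\pi\sum_pp^{-1+\kappa}e^{-p/y}+O(1)\le(\dim\pi)\log\LL+O(1),$$
because $\kappa\log y\ll1$.
\end{proof}

Call a quadratic character $\theta$ \textit{exceptional} if $\theta=\omega$, or if $\omega\theta$ factors through the image of a bad representation. There are $O(X^{1/1000})$ exceptional characters.

Suppose first that neither $\chi_1$ nor $\chi_2$ is exceptional. For each representation of $\mathcal F$ arising from this pair, one of $\chi_1^*,\chi_2^*$ factors through its image. Indeed, in dimensions one and two such a character is the determinant, and $\pi_1\otimes\pi_2$ is faithful on $S_3\times S_3$. Hence every constituent of $\pi_1\otimes\pi_2$ is good, apart from the characters $1$ and $\chi_k$ that appear when $\psi=0$. For those two we use the elementary bounds
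$$\zeta(s)\ll\kappa^{-1}(2+|\im s|)^\kappa,\qquad L(s,\chi_k)\ll\kappa^{-1}\big(d_1d_2(2+|\im s|)\big)^\kappa,$$
which hold for $\re s\ge1-\kappa$ and $|s-1|\ge\kappa$. If also $|\im s|\le X^\delta/2$, then Lemmas \ref{factorization} and \ref{good}, together with \eqref{primes}, give
$$L(s,\pi_1\otimes\pi_2)E(s)\ll\LL^8(d_1d_2)^\kappa(2+|\im s|)^{2\kappa}.$$

For large $T$, we apply Perron's formula at height $T^\delta\le X^{\delta/2}$ and move the contour to $\re s=1-\kappa$. The truncation and the horizontal segments contribute $O(\LL^8(d_1d_2)^\kappa T^{1-\delta/2})$. The vertical segment contributes $O(\LL^8(d_1d_2)^\kappa T^{1-3\kappa/4}\log T)$. Since $\log T\ll\LL T^{\kappa/4}$, we find that
\begin{equation}\label{goodpair}
S(\chi,\psi)=\mathbf 1_{\psi=0}R(\chi)+O\big(\LL^9(d_1d_2)^\kappa T^{1-\kappa/2}\big).
\end{equation}
This also holds for bounded $T$, where both $S(\chi,\psi)$ and $R(\chi)$ are within the error. By \eqref{numberpsi} and \eqref{weighted}, the errors in \eqref{goodpair} add up to $O(Y\LL^{12})$.

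Now suppose that one character is exceptional, say $\chi_1$. Both $S(\chi,\psi)$ and $R(\chi)$ are $O(X^\epsilon Y/H)$. Ellenberg and Venkatesh \cite{EV} proved that $h_3(K)\ll|D_K|^{1/3+\epsilon}$ for quadratic $K$. As $H>Y^{1/20}$, this gives
$$\frac{h(ad_1)h(ad_2)}H\ll X^\epsilon a^{-1/3}(d_1d_2)^{-7/6}\ll X^\epsilon H^{-1/12}d_2^{-25/24}\ll X^{-1/480+\epsilon}d_2^{-25/24}.$$
Given $\chi_1$, there are $O(X^\epsilon)$ choices for $a$, and the sum over $d_2$ converges. These pairs therefore contribute $O(YX^{1/1000-1/480+\epsilon})=O(Y)$. Altogether,
\begin{equation}\label{second}
\sum_{Y^{1/20}<H(\chi)\le Y}\sum_\psi S(\chi,\psi)=\sum_{Y^{1/20}<H(\chi)\le Y}R(\chi)+O(Y\LL^{12}).
\end{equation}

\subsection{The Third Sum}
By symmetry, it is enough to count the classes with $x_1=0$. Let $u$ be the product of the primes dividing $d_1$ at which $x_2$ ramifies, and let $t$ be the product of the primes not dividing $mad_1d_2$ at which it ramifies. By \eqref{table}, we have $|D_{L_x}|^{1/2}\ge Hut^2$. Allowing ramification at one more prime multiplies the number of classes in $H^1(\Q,M_2)$ by at most three, so there are $O(\tau_3(ut)h(ad_2))$ classes for given $u$ and $t$. Their total number is
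$$\ll h(ad_2)\sum_{u\mid d_1}\tau_3(u)\sum_{t^2\le T/u}\tau_3(t)\ll h(ad_2)\sum_{u\mid d_1}\tau_3(u)\left(\frac Tu\right)^{1-\kappa}\ll\LL^3h(ad_2)T^{1-\kappa},$$
by \eqref{primes}. Now \eqref{weighted} gives
\begin{equation}\label{thirdsum}
\sum_{H(\chi)\le Y}N_0(\chi)\ll Y\LL^6.
\end{equation}

We substitute \eqref{first}, \eqref{second} and \eqref{thirdsum} into \eqref{thesum} and apply Lemma \ref{residues}. Since $2Y\log Y=X^{1/2}\log X$, this proves Theorem \ref{local}.

Theorem \ref{main} is the case in which $\mathcal K$ and $\Sigma$ impose no restriction. Every pair of local characters lifts to $G$, so all of the local factors are then positive, and hence so are $\alpha$ and $\beta$. Finally, the cubic subfields of the normal closure of $L$ are those cut out by $\phi_1$ and $\phi_2$, and the one cut out by $\phi_i$ is pure exactly when $\chi_i=\omega$. All of our error terms were bounded in absolute value pair by pair, so the last sentence of Theorem \ref{main} follows from the last sentence of Lemma \ref{residues}. \qed

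\begin{thebibliography}{MTTW}

\bibitem[ALWW]{ALWW} B. Alberts, R. J. Lemke Oliver, J. Wang, and M. M. Wood, \textit{Inductive methods for counting number fields}, J. Reine Angew. Math. \textbf{835} (2026), 3--61.

\bibitem[AO]{AO} B. Alberts and E. O'Dorney, \textit{Harmonic analysis and statistics of the first Galois cohomology group}, Res. Math. Sci. \textbf{8} (2021); arXiv:2102.11223.

\bibitem[ASVW]{ASVW} S. A. Altu\u g, A. Shankar, I. Varma, and K. H. Wilson, \textit{The number of $D_4$-fields ordered by conductor}, J. Eur. Math. Soc. \textbf{23} (2021), 2733--2785.

\bibitem[AC]{AC} J. Arthur and L. Clozel, \textit{Simple algebras, base change, and the advanced theory of the trace formula}, Annals of Mathematics Studies 120, Princeton University Press, 1989.

\bibitem[BF]{BF} K. Belabas and \'E. Fouvry, \textit{Discriminants cubiques et progressions arithm\'etiques}, Int. J. Number Theory \textbf{6} (2010), 1491--1529.

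\bibitem[BW]{BW} M. Bhargava and M. M. Wood, \textit{The density of discriminants of $S_3$-sextic number fields}, Proc. Amer. Math. Soc. \textbf{136} (2008), 1581--1587.

\bibitem[CT]{CT} H. Cohen and F. Thorne, \textit{Dirichlet series associated to cubic fields with given quadratic resolvent}, Michigan Math. J. \textbf{63} (2014), 253--273.

\bibitem[EV]{EV} J. S. Ellenberg and A. Venkatesh, \textit{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. IMRN (2007), Art. ID rnm002.

\bibitem[Fri]{Fri} M. Friedrichsen, \textit{A secondary term for $D_4$ quartic fields ordered by conductor}, arXiv preprint, 2021.

\bibitem[GS]{GS} A. Granville and K. Soundararajan, \textit{The distribution of values of $L(1,\chi_d)$}, Geom. Funct. Anal. \textbf{13} (2003), 992--1028.

\bibitem[HP]{HP} D. R. Heath-Brown and L. B. Pierce, \textit{Averages and moments associated to class numbers of imaginary quadratic fields}, Compos. Math. \textbf{153} (2017), 2287--2309.

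\bibitem[Kl\"u05]{Klu05} J. Kl\"uners, \textit{A counterexample to Malle's conjecture on the asymptotics of discriminants}, C. R. Math. Acad. Sci. Paris \textbf{340} (2005), 411--414.

\bibitem[Kl\"u12]{Klu12} J. Kl\"uners, \textit{The distribution of number fields with wreath products as Galois groups}, Int. J. Number Theory \textbf{8} (2012), 845--858.

\bibitem[KM]{KM} E. Kowalski and P. Michel, \textit{Zeros of families of automorphic $L$-functions close to $1$}, Pacific J. Math. \textbf{207} (2002), 411--431.

\bibitem[LS]{LS} D. Loughran and T. Santens, \textit{Malle's conjecture and Brauer groups of stacks}, arXiv:2412.04196.

\bibitem[Mal02]{Mal02} G. Malle, \textit{On the distribution of Galois groups}, J. Number Theory \textbf{92} (2002), 315--329.

\bibitem[Mal04]{Mal04} G. Malle, \textit{On the distribution of Galois groups, II}, Experiment. Math. \textbf{13} (2004), 129--135.

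\bibitem[MTTW]{MTTW} R. Masri, F. Thorne, W.-L. Tsai, and J. Wang, \textit{Malle's conjecture for $G\times A$, with $G=S_3,S_4,S_5$}, arXiv preprint, 2020.

\bibitem[Sch]{Sch} A. Scholz, \textit{\"Uber die Beziehung der Klassenzahlen quadratischer K\"orper zueinander}, J. Reine Angew. Math. \textbf{166} (1932), 201--203.

\bibitem[Shi]{Shiu} P. Shiu, \textit{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem[Wri]{Wri} D. J. Wright, \textit{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. (3) \textbf{58} (1989), 17--50.

\bibitem[Yua]{Yuan} H. Yuan, \textit{Counting sextic $S_4$-fields of type 6T7}, arXiv:2612.14197.

\end{thebibliography}

\end{document}
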